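\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
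\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\lessapprox}

\title{Failure of the Steady Prandtl Expansion in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The steady Prandtl expansion has been justified for planar and for axisymmetric flows. We show that it is false in three dimensions, for every attached layer on a concave wall. After a perturbation of the inflow which is smaller than every power of the viscosity $\nu$, every steady solution of the unforced Navier--Stokes equations differs from the expansion by at least $\nu^{3/8+o(1)}$ in $L^\infty$, whatever the outflow data. The error in the planar theory is $O(\nu^{1/2})$. The expansion also fails for a generic smooth inflow profile independent of $\nu$. The mechanism is G\"ortler's centrifugal instability, and the proof is local.
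\end{abstract}

\section{Introduction}

\subsection{Steady Prandtl Equation on a Curved Wall}

We consider the three-dimensional steady Navier--Stokes equations
\begin{equation}\label{NS}
\bu\cdot\nabla\bu+\nabla p=\nu\Delta\bu,\qquad \operatorname{div}\bu=0
\end{equation}
near a wall $\Gamma\times\R$, where $\Gamma$ is a smooth plane curve. Let $x$ be arclength along $\Gamma$, $y$ the distance to the wall, and $z$ the spanwise variable. Let $\bt$ be the unit tangent and $\bn$ the unit normal pointing into the fluid. The curvature is defined by $\bt'=\kappa\bn$, so the wall is \emph{concave} where $\kappa>0$. We write $\bu=u\bt+v\bn+w\mathbf e_z$ and $Y=y/\sqrt\nu$.

Let $\bu_E$ be a smooth planar Euler flow tangent to the wall, with slip velocity $u_e(x)>0$ and wall pressure $p_E(x)$. The Prandtl equations do not involve $\kappa$:
\begin{equation}\label{Pr}
\begin{aligned}
&u_P\p_xu_P+v_P\p_Yu_P-\p_Y^2u_P=-p_E',\qquad \p_xu_P+\p_Yv_P=0,\\
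&(u_P,v_P)|_{Y=0}=0,\qquad u_P|_{Y\uparrow\infty}=u_e,\qquad u_P|_{x=0}=U.
\end{aligned}
\end{equation}
Oleinik \cite[Theorem 2.1.1]{OS} solved \eqref{Pr} for small $x$ when $U$ is smooth with bounded derivatives, tends to $u_e(0)$, and is \emph{attached}:
\begin{equation}\label{Ol}
U(0)=0,\qquad U'(0)>0,\qquad U>0\text{ for }Y>0,\qquad U''-p_E'(0)=O(Y^2).
\end{equation}
The equations determine the normal velocity at the inflow:
\begin{equation}\label{VU}
v_P|_{x=0}=V[U]:=-U\int_0^Y\frac{U''-p_E'(0)}{U^2}\,dY'.
\end{equation}
Prandtl's expansion asserts that \eqref{NS} has solutions of the form
\begin{equation}\label{exp}
\bu=\bu_E+\big(u_P(x,Y)-u_e(x)\big)\bt+O(\sqrt\nu)\qquad\text{in }L^\infty .
\end{equation}

For a flat wall and constant pressure, Guo and Iyer \cite{GI1} proved higher regularity for \eqref{Pr} and constructed the expansion to any order. They justified it for planar flows in \cite{GI2}. Further planar results are due to G\'erard-Varet and Maekawa \cite{GVM}, Gao and Zhang \cite{GZ}, Iyer and Masmoudi \cite{IM} and, for curved walls, Gao and Xin \cite{GX}. Guo, Li, Ma and Zhang \cite{GLMZ} recently treated axisymmetric flows with swirl in a pipe. In all of these works the solution depends on two variables. We ask whether the theory survives for smooth data without symmetry, and we answer in the negative.

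The obstruction is local. Fix $L>0$ and $0<r<Y_0$, and set
\[
\Sigma=\{|Y-Y_0|\le r,\ |z|\le r\},\qquad
\cD_\nu=\{0\le x<L,\ |y/\sqrt\nu-Y_0|<r,\ |z|<r\}.
\]
The box $\cD_\nu$ lies inside the boundary layer and does not touch the wall.

\begin{definition}
A \emph{solution with inflow} $(U,\bV)\in C^\infty(\Sigma;\R\times\R^2)$ is a solution of \eqref{NS} which is smooth in $\cD_\nu$ and satisfies $u=U(Y,z)$ and $(v,w)=\sqrt\nu\,\bV(Y,z)$ at $x=0$. Nothing is prescribed on the other faces of $\cD_\nu$.
\end{definition}

The expansion \eqref{exp} gives $u=O(1)$ and $(v,w)=O(\sqrt\nu)$ in $\cD_\nu$. We shall rule out the weaker bounds
\begin{equation}\label{P}
|u|\le M,\qquad |v|+|w|\le\nu^{\frac38+\alpha}.
\end{equation}

\begin{theorem}\label{thm.main}
Let $(U^\nu,\bV^\nu)$ be a family bounded in $C^\infty(\Sigma)$ such that, for some $c_0>0$,
\begin{equation}\label{Ray}
U^\nu(Y_0,0)\ge c_0,\qquad \kappa(0)\,\p_YU^\nu(Y_0,0)\ge c_0 .
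\end{equation}
Set $n=\lfloor\nu^{-9/16}\rfloor$, and let $\mathbf d^\nu$ satisfy $|\p_Y^i\p_z^j\mathbf d^\nu|\le C_{ij}n^j$ on $\Sigma$ for all $i,j$ (for instance $\mathbf d^\nu=0$). Fix any $N\ge1$, $M>0$ and $\alpha>0$. Then, for all sufficiently small $\nu$, no solution with inflow
\begin{equation}\label{data}
\big(U^\nu+\nu^N\cos nz,\ \ \bV^\nu+\nu^N\mathbf d^\nu\big)
\end{equation}
satisfies \eqref{P} throughout $\cD_\nu\cap\{x\le\nu^{1/4}|\log\nu|^2\}$.
\end{theorem}

Condition \eqref{Ray} is Rayleigh's criterion for centrifugal instability \cite{Ra}. If $\kappa(0)>0$, \emph{every} attached profile satisfies it for small $Y_0$, including the Blasius profile. On a convex wall it holds where the profile decreases. The solutions in Theorem \ref{thm.main} are not assumed to be unique, periodic or symmetric, nor to have bounded derivatives in the Prandtl variables.

\subsection{Consequences for the inviscid limit}

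Let $\Omega=\{0<x<L,\ 0<y<y_*,\ |z|<1\}$, with $L$ and $y_*$ such that $(x,y,z)$ are coordinates on $\overline\Omega$, and take $r<1$. We say that a family $\bu_s^\nu$ of smooth divergence-free fields on $\overline\Omega$, vanishing at $y=0$, is of \emph{Prandtl type} if $(u_s^\nu,\nu^{-1/2}v_s^\nu,\nu^{-1/2}w_s^\nu)$ is uniformly bounded in $\cD_\nu$ and its trace $(U^\nu,\bV^\nu)$ at $x=0$ is bounded in $C^\infty(\Sigma)$. A smooth Prandtl expansion truncated at any order is an example.

\begin{theorem}[Instability beyond all orders]\label{thm.inst}
Let $\bu_s^\nu$ be of Prandtl type and satisfy \eqref{Ray}. There are smooth functions $\tilde u^\nu$, compactly supported in the inflow face and of mean zero, with
\[
\|\tilde u^\nu\|_{C^m}=O(\nu^j)\qquad\text{for all }m,j,
\]
such that the following holds. The problem \eqref{NS} in $\Omega$, with $\bu=\bu_s^\nu+\tilde u^\nu\bt$ on $\p\Omega$, has at least one $H^1$ weak solution. For each $\alpha>0$ and all sufficiently small $\nu$, every such solution satisfies
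\begin{equation}\label{far}
\|\bu-\bu_s^\nu\|_{L^\infty(\Omega)}\ge\nu^{\frac38+\alpha}.
\end{equation}
The bound \eqref{far} remains true if the data on the other faces of $\Omega$ are changed arbitrarily.
\end{theorem}

The perturbed and unperturbed data have the same asymptotic expansion. The theorem applies in particular to exact solutions for which \eqref{exp} is true.

\begin{proposition}\label{prop.Hamel}
On a concave arc of a logarithmic spiral there is a family $\bu_s^\nu$ of exact planar solutions of \eqref{NS} which is of Prandtl type and satisfies \eqref{exp} and \eqref{Ray}.
\end{proposition}

The perturbation need not depend on $\nu$. Let $\kappa(0)>0$, let $\bar U(Y)$ be an attached profile, and choose $Y_0$ with $\bar U'(Y_0)>0$. In the Fr\'echet space of smooth functions $\tilde U(Y,z)$ supported in $\Sigma$, consider the open neighborhood of zero
\[
\mathcal U=\{\tilde U:\ \bar U+\tilde U>0\text{ on }\Sigma,\quad \p_Y(\bar U+\tilde U)(Y_0,0)>0\}.
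\]
For each $z$, the profile $U=\bar U+\tilde U$ satisfies \eqref{Ol} and agrees with $\bar U$ near the wall. Since $p_E$ does not depend on $z$, solving \eqref{Pr} with $z$ as a parameter gives a solution $(u_P,v_P,0)$ of the three-dimensional Prandtl system. Its inflow is $\big(U,(V[U],0)\big)$.

\begin{theorem}[Failure for generic smooth data]\label{thm.gen}
For every $\tilde U$ in a dense $G_\delta$ subset of $\mathcal U$, and all $M,\alpha>0$, there are arbitrarily small $\nu$ for which no solution with inflow $\big(U,(V[U],0)\big)$ satisfies \eqref{P} in $\cD_\nu$. In particular, no family of solutions with this inflow obeys \eqref{exp} as $\nu\to0$, even with the error weakened to $O(\nu^{3/8+\alpha})$.
\end{theorem}

The closest rigorous results concern time-dependent flows. Grenier \cite{Gr} showed that perturbations of size $\nu^N$ of inviscidly unstable shear layers grow to size $\nu^{1/4}$. Grenier and Nguyen \cite{GrN} reached size one, allowing a small force. The steady theorems quoted above do not suffer from these temporal instabilities, and we know of no earlier counterexample for a steady attached layer.

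The physical mechanism used here is classical. It was found by G\"ortler \cite{Go}, and its short-wave regimes were described by formal asymptotics in \cite{Ha,HL,DHS}. Our scaling comes from these works. In particular, $\nu^{3/8}$ is the size of the normal velocity in the nonlinear vortices of Hall and Lakin \cite{HL}.

We do not prove that $u-u_P$ reaches size one, or that convergence to $\bu_E$ fails. We do not describe the flow further downstream, and we make no claim about flat walls or the optimality of the exponent $\frac38$.

\subsection{Notations}

We set $\eta=\nu^{1/8}$ and $\langle\Lambda\rangle=1+\Lambda$. Constants never depend on $\nu$. We write $A\la B$ if, for every $\gamma>0$ and every $j$,
\[
A\le C_{\gamma,j}\,(\eta^{-\gamma}B+\eta^j).
\]
Thus powers of $|\log\eta|$ are $\la1$. A function is \emph{negligible} if it and each of its derivatives are uniformly $O(\eta^j)$ for every $j$. In the next subsection and in Section \ref{sec.2}, $\nabla$ and $\Delta$ act in the two cross-stream variables only. The corresponding Fourier variable is $\xi=(\xi_2,\xi_3)$, and \emph{spectrum} means support in $\xi$. We write $D=-i\nabla$ and $e_2=(1,0)$, and $\PP$ is the Leray projector on $\R^2$.

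\subsection{Main Ideas}

On the streamwise scale $\nu^{1/4}$ and the cross-stream scale $\nu^{5/8}$, the main part of \eqref{NS} is
\begin{equation}\label{model}
\theta_t-\Delta\theta+W_2=0,\qquad \bW_t-\Delta\bW+\nabla P+\theta e_2=0,\qquad\nabla\cdot\bW=0 .
\end{equation}
Here $t$ is the rescaled $x$, $\theta$ is the change in $u$ divided by $\nu^{1/8}$, and $\bW$ is $(v,w)$ divided by $\nu^{3/8}$. A spanwise mode of wavenumber $k$ grows like $e^{(1-k^2)t}$. We assume that a solution obeys \eqref{P} and show that it contains this mode, which then violates the bounds. Arguing from a hypothetical solution is in the spirit of M\'etivier \cite{Me} and Lerner, Morimoto and Xu \cite{LMX}. Following a fastest growing mode for a logarithmic time is in the spirit of \cite{Gr}. There are three difficulties.

First, \eqref{NS} is elliptic, so the flow downstream might cancel the mode. We factor the Oseen operator exactly into forward and backward parts. At wavelengths shorter than the thickness of the layer, the backward part has very short range (Lemmas \ref{lem.formula} and \ref{lem.lin}).

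Second, \eqref{P} gives no smallness for $\theta$. However, the exact continuity equation is $\delta\theta_t+\nabla\cdot\bW=0$ with $|\delta|\sim\eta$, and it rewrites the quasilinear term as
\begin{equation}\label{trick}
\delta\theta\theta_t=-\nabla\cdot(\theta\bW)+\bW\cdot\nabla\theta .
\end{equation}
Every nonlinear transport term then contains the small factor $\bW$. This forces $\theta$ to be small (Lemma \ref{lem.small}).

Third, the low frequencies of the solution are unknown and may be much larger than $\nu^N$. They reach the unstable mode only through repeated interactions, and each tenfold increase in frequency gains a factor $\eta^\alpha$ (Lemma \ref{lem.step}). After finitely many steps their effect is smaller than the mode.

\section{Growth of the G\"ortler mode}\label{sec.2}

In this section we prove Theorem \ref{thm.main}. Decreasing $\alpha$ weakens \eqref{P}, so we take $\alpha\le\frac1{10}$. We assume throughout, for contradiction, that along a sequence $\nu\to0$ there are solutions with inflow \eqref{data} satisfying \eqref{P} for $x\le\nu^{1/4}|\log\nu|^2$.

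\subsection{The Rescaled System}

We use the standard local regularity theory in the following form. It follows from the Caccioppoli inequality and the interior and boundary estimates for the Stokes system; see \cite{GM} and \cite[Chapters IV and IX]{Ga}.

\begin{itemize}
\item[(R)] Let $\bu$ be an $H^1$ weak solution of \eqref{NS} with $\nu=1$ in a unit ball, or in a unit half-ball with smooth Dirichlet data on the flat side. If $\bu$ is bounded, then it is smooth in the concentric (half-)ball of radius $\frac12$. There, each derivative of $\bu$ and of $p$ of positive order is bounded in terms of $\|\bu\|_\infty$ and finitely many derivatives of the data.
\end{itemize}

The inflow face is flat, and the $j$th derivatives of the data in $(y,z)$ are $O(\nu^{-j})$. Applying (R) on balls of radius comparable to $\nu$, we obtain
\begin{equation}\label{crude}
|\p_{x,y,z}^j\bu|+|\p_{x,y,z}^jp|\le C_j\nu^{-j}\qquad(j\ge1)
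\end{equation}
for $x\le\frac12\nu^{1/4}|\log\nu|^2$, $|Y-Y_0|\le\frac r2$, $|z|\le\frac r2$.

Let $h=1-\kappa(x)y$ and $\bq=(q_2,q_3)=h(v,w)$. The metric is $h^2dx^2+dy^2+dz^2$, and \eqref{NS} reads
\begin{equation}\label{NSc}
\begin{aligned}
&u_x+\nabla\cdot\bq=0,\\
&uu_x+\bq\cdot\nabla u-\frac\kappa huq_2+p_x=\nu\big(h^{-1}u_{xx}+h\Delta u+\mathcal M_1\big),\\
&\frac1h\p_x\Big(\frac{u\bq}h\Big)+\frac1h\nabla\cdot\Big(\frac{\bq\otimes\bq}h\Big)+\frac\kappa hu^2e_2+\nabla p
=\nu\big(h^{-3}\bq_{xx}+h^{-1}\Delta\bq+\mathcal M_2\big).
\end{aligned}
\end{equation}
The terms $\mathcal M_i$ are linear in $(u,\bq)$ and their first derivatives, with fixed smooth coefficients.

Put $U_0=U^\nu(Y_0,0)$, $U_1=\p_YU^\nu(Y_0,0)$ and
\[
\ell_1=\Big(\frac{U_0}{2\kappa(0)U_1}\Big)^{1/2},\qquad
\ell_2=\Big(\frac{\ell_1}{U_0}\Big)^{1/2},\qquad
a=\frac{\ell_2}{\ell_1}\eta^3,\qquad
\delta=\frac{\ell_2U_1}{U_0}\eta .
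\]
By \eqref{Ray}, $\ell_1\sim\ell_2\sim1$, $a\sim\eta^3$ and $|\delta|\sim\eta$. We introduce $t$, $X=(X_2,X_3)$ and new unknowns by
\begin{gather*}
x=\ell_1\eta^2t,\qquad (y-\sqrt\nu\,Y_0,\,z)=\ell_2\eta^5X,\\
u=U_0\rho,\qquad \rho=\rho_0(X)+\delta\theta,\qquad \bq=U_0a\bW,\qquad p=U_0^2a^2P .
\end{gather*}
Here $\rho_0=U^\nu/U_0$, and $P$ is normalized to vanish at the origin. We write $\bU=(\theta,\bW)$. The inflow value of $\theta$ is
\[
\theta_0=\pm\eps\cos kX_3,\qquad \eps:=\frac{\nu^N}{U_0|\delta|}\sim\eta^{8N-1},\qquad k:=n\ell_2\eta^5\sim\eta^{1/2}.
\]
We work in the cylinders
\[
Q_s=[0,T+s]\times\{|X|\le sR\},\qquad T=\log\frac1\eps,\qquad R=\eta^{\alpha-1},\qquad 0<s\le2 .
\]
For small $\nu$, \eqref{P} and \eqref{crude} hold in $Q_2$. In particular,
\begin{equation}\label{hyp}
|\bW|\le C\eta^{8\alpha},\qquad |\eta\theta|\le C\qquad\text{in }Q_2 .
\end{equation}

\begin{definition}
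A function $F$ is \emph{tame} if, for some $m$, $|\p_t^i\nabla^jF|\le C_{ij}\eta^{-m-6i-3j}$ for all $i,j$. A function $c$ is \emph{slow} if $|\p_t^i\nabla^jc|\le C_{ij}R^{-j}$ for all $i,j$.
\end{definition}

By \eqref{crude}, $\theta$, $\bW$ and $P$ are tame in $Q_2$. From now on $c$ denotes a slow coefficient, possibly tensor valued, which may change from term to term. Since $|\nabla^j\rho_0|\le C_j\eta^j$ and $\eta R=\eta^\alpha$, we have in $Q_2$
\begin{equation}\label{coef}
\rho_0=1+\eta^\alpha c,\qquad \delta^{-1}\nabla\rho_0=e_2+\eta^\alpha c,\qquad h^{\pm1}=1+\eta^4c,\qquad \frac{\kappa}{\kappa(0)}=1+\eta^\alpha c .
\end{equation}
Let $\nabla_a=(a\p_t,\nabla)$ and $\Delta_a=a^2\p_t^2+\Delta$, and let $\nabla_a^{\le j}$ stand for all such derivatives of order at most $j$. Then \eqref{NSc} becomes $\rho_t+\nabla\cdot\bW=0$ together with
\begin{align*}
&\rho\rho_t+\bW\cdot\nabla\rho+\eta^5c\rho W_2+a^2P_t
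=\Delta_a\rho+\eta^4c\nabla_a^2\rho+\eta^5c\nabla_a^{\le1}(\rho,a\bW),\\
&\frac1h\p_t\Big(\frac{\rho\bW}h\Big)+\frac1h\nabla\cdot\Big(\frac{\bW\otimes\bW}h\Big)+\frac{\kappa}{\kappa(0)h}\frac{\rho^2}{2\delta}e_2+\nabla P\\
&\hspace{52mm}=\Delta_a\bW+\eta^4c\nabla_a^2\bW+\eta^5c\nabla_a^{\le1}(\rho/a,\bW).
\end{align*}
We insert $\rho=\rho_0+\delta\theta$, divide the first equation by $\delta$, and use \eqref{trick} and \eqref{coef}. With $\cL=\p_t-\Delta_a$, the result is the Oseen system
\begin{equation}\label{Os}
\cL\theta+\delta^{-1}a^2P_t=f,\qquad \cL\bW+\nabla P=\bg,\qquad \delta\theta_t+\nabla\cdot\bW=0,
\end{equation}
with right-hand side
\begin{equation}\label{F}
(f,\bg)=\cF(\bU):=-(W_2,\theta e_2)+\eta^{-1}c+\cR(\bU)+\cQ(\bU,\bW)+(0,\eta c\theta^2).
\end{equation}
The linear map $\cR=(\cR_1,\cR_2)$ and the bilinear map $\cQ=(\cQ_1,\cQ_2)$ have the form
\begin{equation}\label{RQ}
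\begin{aligned}
\cR_1(\bU)&=\eta^\alpha c(X)\theta_t+\eta^\alpha c\bW+\eta^4c\nabla_a^{\le2}\theta+\eta^7c\nabla_a\bW,\\
\cR_2(\bU)&=\eta^\alpha\p_t(c\bW)+\eta^\alpha c\bU+\eta^4c\nabla_a^{\le2}\bW+\eta^3c\nabla_a\theta,\\
\cQ_1(\bU,\widetilde\bW)&=\nabla\cdot(\theta\widetilde\bW)-2\widetilde\bW\cdot\nabla\theta+c\theta\widetilde\bW,\\
\cQ_2(\bU,\widetilde\bW)&=\eta\p_t(c\theta\widetilde\bW)+\nabla\cdot(c\bW\otimes\widetilde\bW)+c\theta\widetilde\bW+c\bW\otimes\widetilde\bW .
\end{aligned}
\end{equation}

We next extend everything to $[0,\infty)\times\R^2$. Let $\zeta$ be a slow cut-off equal to $1$ on $Q_1$ and supported in $Q_{3/2}$. We multiply $\bW$, $P$ and all the coefficients $c$ by $\zeta$, and then redefine
\begin{equation}\label{thetaW}
\theta=\theta_0-\delta^{-1}\int_0^t\nabla\cdot\bW\,d\tau .
\end{equation}
Nothing changes in $Q_1$. The new functions are globally tame, and $|\bW|\le C\eta^{8\alpha}$ everywhere. They solve \eqref{Os} everywhere, with $(f,\bg)$ equal to $\cF(\bU)$ plus a tame function that vanishes on $Q_1$.

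For $\lambda\in\{0,1\}$ and $0<s\le1$ we define the norms
\begin{align*}
\|F\|_{\lambda,s}&=\sup_{Q_s}e^{-\lambda t}|F|,\\
\cN'_{\lambda,s}(\bU)&=\|\theta\|_{\lambda,s}+\|\nabla\theta\|_{\lambda,s}+\eta^2\|\nabla\bW\|_{\lambda,s},\\
\cN_{\lambda,s}(\bU)&=\cN'_{\lambda,s}(\bU)+\|\bW\|_{\lambda,s}.
\end{align*}
Fix a smooth $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$, and let
\[
K=\eta^{1-2\alpha},\qquad K_m=10^mK,\qquad S_m=\chi(|D|/K_m),\qquad H_m=1-S_m .
\]
The indices $m$ and $s$ are always independent of $\nu$. Note that $KR=\eta^{-\alpha}$, and that $H_m\theta_0=\theta_0$ for small $\nu$ because $K_m\ll k$. The solution of \eqref{model} with data $(\theta_0,0)$ is
\[
\bZ_*=e^{-k^2t}\big(\theta_0\cosh t,\ -\theta_0\sinh t\;e_2\big).
\]

\begin{proposition}\label{prop.main}
For every $s<1$ and every $m\ge8N/\alpha+1$,
\begin{equation}\label{main.est}
\cN_{0,s}(\bU)\la\eta^{6\alpha},\qquad \cN_{1,s}(H_m\bU-\bZ_*)\la\eta^\alpha\eps .
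\end{equation}
\end{proposition}

Theorem \ref{thm.main} will follow by comparing these two estimates at $t=T$.

\subsection{Localization}

Below, $0<s'<s\le1$ are arbitrary and $\lambda\in\{0,1\}$. When several estimates are used in succession, we insert intermediate values between $s'$ and $s$.

\begin{lemma}\label{lem.loc}
Let $F$ be tame and $c$ slow.
\begin{enumerate}
\item[(i)] $\|\nabla_aF\|_{\lambda,s'}\la\eta^{-3}\|F\|_{\lambda,s}$.
\item[(ii)] $\|S_mF\|_{\lambda,s'}+\|H_mF\|_{\lambda,s'}\la\|F\|_{\lambda,s}$.
\item[(iii)] $H_mc$ is negligible. If $F$ has spectrum in $\{|\xi|\le4K_m\}$, then $H_{m+1}(cF)$ is negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), use the interpolation inequality
\[
|\phi'(0)|\le C_j\Big(\tau^{-1}\sup_{[0,\tau]}|\phi|+\tau^{j-1}\sup_{[0,\tau]}|\phi^{(j)}|\Big),
\]
with $\tau=\eta^{3+\gamma}$ in the $X$ directions and $\tau=\eta^{6+\gamma}$ in $t$. By tameness, the second term is smaller than any given power of $\eta$ once $j$ is large.

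For (ii), the kernel of $S_m$ is bounded by $C_jK_m^2(1+K_m|X|)^{-j}$. Its mass is $O(1)$, and its mass outside $|X|\le(s-s')R$ is $O(\eta^j)$ for all $j$, since $KR=\eta^{-\alpha}$.

For (iii), $|H_mc|\le C_jK^{-j}\sup|\nabla^jc|\le C_j\eta^{\alpha j}$, and likewise for the derivatives of $c$. Hence $(H_mc)F$ is negligible. The function $(S_mc)F$ has spectrum in $\{|\xi|\le6K_m\}$ and is annihilated by $H_{m+1}$.
\end{proof}

Fourier multipliers will be estimated one dyadic block at a time. Let
\[
\Pi_\Lambda=\chi(|D|/\Lambda)-\chi(2|D|/\Lambda),\qquad \Lambda=K,2K,4K,\dots,
\]
so that $H_mF=\sum_\Lambda\Pi_\Lambda H_mF$. Each $\Pi_\Lambda$ obeys the bound in Lemma \ref{lem.loc}(ii). If $F$ is tame, then $|\Pi_\Lambda F|\le C_j\eta^{-m_0}(\eta^3\Lambda)^{-j}$ for some $m_0$ and all $j$; this uses only the $X$ derivatives of $F$. Our operators lose at most fixed powers of $\eta^{-1}$ and $\Lambda$ on a block. Hence the blocks with $\Lambda>\eta^{-3-\gamma}$ contribute $O(\eta^j)$ for all $j$, and there are $O(|\log\eta|)$ other blocks. \emph{It therefore suffices to prove each estimate on a single block with}
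\begin{equation}\label{range}
\Lambda\ge K,\qquad \eta^3\Lambda\la1 .
\end{equation}

On such a block we write $\mathcal K=\cO(q)$ if
\[
\|\mathcal KF\|_{\lambda,s'}\la q\,\|F\|_{\lambda,s}
\]
whenever $F$ has spectrum in $\{\Lambda/2\le|\xi|\le2\Lambda\}$ and is globally bounded by a fixed power of $\eta^{-1}$. These bounds multiply under composition. Suppose the $j$th derivatives of a symbol are at most $C_jq\Lambda^{-j}$ for $|\xi|\sim\Lambda$. Then it acts on the block through a kernel bounded by $C_jq\Lambda^2(1+\Lambda|X|)^{-j}$, and so it is $\cO(q)$ by the proof of Lemma \ref{lem.loc}(ii).

\subsection{The Oseen System with an Inflow Boundary}

Define the symbols
\[
b=\tfrac12\Big(1+\sqrt{1+4a^2|\xi|^2}\Big),\qquad \mu=\frac{|\xi|^2}b,\qquad \beta=\frac b{a^2},\qquad \sigma=\frac{|\xi|}a .
\]
Since $b=1+a^2\mu$, we have the factorizations
\begin{equation}\label{fact}
\cL=b\,(1-\beta^{-1}\p_t)(\p_t+\mu),\qquad -\Delta_a=|D|^2(1-\sigma^{-1}\p_t)(1+\sigma^{-1}\p_t).
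\end{equation}
For $\omega\in\{\mu,\beta,\sigma,|\xi|^2\}$, set
\[
I_\omega F(t)=\int_0^te^{-(t-\tau)\omega}F(\tau)\,d\tau,\qquad J_\omega=\omega I_\omega,\qquad
A_\omega F(t)=\int_t^\infty\omega e^{-(\tau-t)\omega}F(\tau)\,d\tau .
\]
We abbreviate $I=I_{|\xi|^2}$ and $G=b^{-1}I_\mu A_\beta$. For tame $(f,\bg)$ with spectrum in $\{|\xi|\ge K\}$, define $\cT(f,\bg)=(\vartheta,\mathbf w)$ by
\begin{equation}\label{T}
\vartheta=J_\sigma G\Big[A_\sigma f+\frac a\delta(A_\sigma-1)|D|^{-1}\nabla\cdot\bg\Big],\qquad
\mathbf w=G\PP\bg+\delta|D|^{-2}\nabla\vartheta_t .
\end{equation}
Finally, let $\cT_m=\cT H_m$.

\begin{lemma}[Solution formula]\label{lem.formula}
Any tame solution of \eqref{Os} on $[0,\infty)\times\R^2$ with $(\theta,\bW)|_{t=0}=0$ satisfies $H_m(\theta,\bW)=\cT_m(f,\bg)$.
\end{lemma}

\begin{proof}
We work on one block. If $F$ and $F_t$ are bounded, integration by parts gives
\begin{equation}\label{ibp}
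A_\omega\p_t=\p_tA_\omega=\omega(A_\omega-1),\qquad
\p_tI_\omega=1-J_\omega,\qquad
I_\omega\p_tF=F-J_\omega F-e^{-t\omega}F(0).
\end{equation}
Thus $A_\omega(1-\omega^{-1}\p_t)F=F$, and $I_\omega(\p_t+\omega)F=F$ when $F(0)=0$. By \eqref{fact}, $G\cL F=F$ when $F(0)=0$. Applying $\PP$ to the second equation in \eqref{Os} therefore gives $\PP\bW=G\PP\bg$. The third equation gives $(1-\PP)\bW=\delta|D|^{-2}\nabla\theta_t$.

The divergence of the second equation is $|D|^2P=-\delta\cL\theta_t-\nabla\cdot\bg$. Substituting this into the first, we get
\[
(1-\sigma^{-1}\p_t)\,\cL\,(1+\sigma^{-1}\p_t)\theta=f+\delta^{-1}\sigma^{-2}\p_t\nabla\cdot\bg .
\]
At $t=0$ we have $\theta=0$ and $\theta_t=-\delta^{-1}\nabla\cdot\bW=0$. Applying $A_\sigma$, $G$ and $J_\sigma$ in turn, and using \eqref{ibp}, yields \eqref{T}.
\end{proof}

\begin{lemma}[Linear estimates]\label{lem.lin}
For tame functions, with norms taken at $(\lambda,s')$ on the left and at $(\lambda,s)$ on the right,
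\begin{align}
\cN\big(\cT_m(f_0+\nabla\cdot f_1,\ \bg_0+\nabla\cdot\bg_1+\p_t\bg_2)\big)&\la\|(f_0,f_1,\bg_0,\bg_1,\bg_2)\|+\eta^2\|\nabla\bg_2\|,\label{La}\\
\cN'\big(\cT_m(0,\bg_0)\big)&\la\eta^2\|\bg_0\|,\label{Lb}\\
\cN\big(\cT_m(f_0,\bg_0)-I(H_mf_0,\PP H_m\bg_0)\big)&\la\eta^{2\alpha}\|(f_0,\bg_0)\|.\label{Lc}
\end{align}
Moreover, if $c=c(X)$ is slow and $\delta\theta_t+\nabla\cdot\bW=0$, then
\begin{equation}\label{Ld}
\cN\big(\cT_m(c\theta_t,0)\big)\la\cN(\theta,\bW).
\end{equation}
\end{lemma}

\begin{proof}
Fix a block satisfying \eqref{range}. For $|\xi|\sim\Lambda$, each of the four symbols satisfies $\omega\sim\omega(\Lambda)$ and $|\p_\xi^j\omega|\le C_j\omega(\Lambda)\Lambda^{-j}$, uniformly in $a$. Hence
\[
|\p_\xi^je^{-t\omega}|\le C_j\Lambda^{-j}e^{-t\omega(\Lambda)/C}.
\]
Integrating the resulting kernel bounds in time gives $J_\omega=\cO(1)$. Since $b\mu=|\xi|^2$ and $T\la1$, it also gives $b^{-1}I_\mu=\cO(\langle\Lambda\rangle^{-2})$. On the block, $\sigma$ and $\beta$ are at least $\eta^{-2}$. The part of $A_\sigma$ or $A_\beta$ with $\tau-t\ge s-s'$ is therefore exponentially small, and $A_\sigma,A_\beta=\cO(1)$. With \eqref{ibp} we obtain
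\begin{equation}\label{G}
G=\cO(\langle\Lambda\rangle^{-2}),\qquad \p_tG=\cO(1),\qquad G\p_t=\cO(1).
\end{equation}
Because $GF$ vanishes at $t=0$,
\begin{equation}\label{JG}
\p_tJ_\sigma G=J_\sigma\p_tG=\sigma(1-J_\sigma)G .
\end{equation}
We use the middle expression for $f$ and the last one for $\bg$. Then \eqref{T} becomes
\begin{equation}\label{w}
\mathbf w=\delta|D|^{-2}\nabla J_\sigma\p_tGA_\sigma f+G\PP\bg+(1-J_\sigma)G(A_\sigma-1)|D|^{-2}\nabla\nabla\cdot\bg .
\end{equation}
Recall that $a/|\delta|\sim\eta^2$. From \eqref{T}, \eqref{G} and \eqref{w}, the maps from $F$ to $\vartheta$ and $\mathbf w$ have the following sizes:
\begin{equation}\label{table}
\begin{array}{c|cccc}
 & f=F & f=\p_tF & \bg=F & \bg=\p_tF\\ \hline
\vartheta & \langle\Lambda\rangle^{-2} & 1 & \eta^2\langle\Lambda\rangle^{-2} & \eta^2\\
\mathbf w & \eta\Lambda^{-1} & \text{not used} & \langle\Lambda\rangle^{-2} & 1
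\end{array}
\end{equation}
A gradient costs a factor $\Lambda$, or may be moved onto the input. Since $\eta\Lambda^{-1}\le\eta^{2\alpha}$ and $\eta^3\Lambda\la1$, the first and third columns give \eqref{Lb}, and \eqref{La} for $f_0,f_1,\bg_0,\bg_1$. For $\bg_2$ we use the last column and move the gradients in $\cN$ onto $\bg_2$.

For \eqref{Lc}, the identities \eqref{JG} and \eqref{ibp} give
\[
(1-J_\sigma)G=\sigma^{-1}J_\sigma\p_tG=\cO(a/\Lambda),\qquad G(A_\sigma-1)=\sigma^{-1}G\p_tA_\sigma=\cO(a/\Lambda).
\]
Using $I_\mu-I=(|\xi|^2-\mu)I_\mu I$ and $|\xi|^2-\mu=a^2\mu^2$, we also have
\begin{align*}
G-I&=b^{-1}I_\mu(A_\beta-1)+(b^{-1}-1)I_\mu+(I_\mu-I)\\
&=a^2\big(b^{-2}I_\mu\p_tA_\beta-b^{-1}J_\mu+b^{-1}J_\mu J_{|\xi|^2}\big)=\cO(a^2).
\end{align*}
So the maps $f_0\mapsto\vartheta$ and $\bg_0\mapsto\mathbf w$ differ from $I$ and $I\PP$ by $\cO(a/\Lambda+a^2)$. In the norm $\cN$ this costs at most $\langle\Lambda\rangle(a/\Lambda+a^2)\la\eta^2$. By \eqref{table}, the maps $f_0\mapsto\mathbf w$ and $\bg_0\mapsto\vartheta$ cost $\eta^{2\alpha}$ and $\eta^2$. This proves \eqref{Lc}.

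For \eqref{Ld}, we write the forcing in three ways:
\[
c\theta_t=\p_t(c\theta)=-\delta^{-1}c\,\nabla\cdot\bW=-\delta^{-1}\big(\nabla\cdot(c\bW)-\nabla c\cdot\bW\big).
\]
By \eqref{table}, the first bounds $\vartheta$ and $\nabla\vartheta$ by $\|\theta\|+\|\nabla\theta\|$. The second bounds $\nabla\mathbf w$ by $\|\nabla\bW\|$. The third bounds $\mathbf w$ by $(1+(\Lambda R)^{-1})\|\bW\|$, and $\Lambda R\ge1$.
\end{proof}

\subsection{Nonlinear Estimates}

\begin{lemma}\label{lem.RQ}
Let $\bU=(\theta,\bW)$ be any tame pair with $\delta\theta_t+\nabla\cdot\bW=0$, and let $\widetilde\bW$ be tame. If $\lambda,\lambda_1,\lambda_2\in\{0,1\}$ and $\lambda=\lambda_1+\lambda_2$, then
\begin{align}
\cN_{\lambda,s'}\big(\cT_m\cR(\bU)\big)&\la\eta^\alpha\cN_{\lambda,s}(\bU),\label{estR}\\
\cN_{\lambda,s'}\big(\cT_m\cQ(\bU,\widetilde\bW)\big)&\la\cN_{\lambda_1,s}(\bU)\,\|\widetilde\bW\|_{\lambda_2,s}.\label{estQ}
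\end{align}
\end{lemma}

\begin{proof}
We go through \eqref{RQ}. The term $\eta^\alpha c(X)\theta_t$ is handled by \eqref{Ld}, and all others by \eqref{La}. This is immediate for the terms with prefactor $\eta^\alpha$.

The divergence relation gives $|a\theta_t|\le C\eta^2|\nabla\bW|$, so $\|\nabla_a\theta\|\le C\cN(\bU)$. This controls $\eta^3c\nabla_a\theta$. By Lemma \ref{lem.loc}(i),
\[
\eta^4\|\nabla_a^{\le2}\theta\|\la\eta\,\cN(\bU),\qquad \eta^4\|\nabla_a^{\le1}\bW\|\la\eta\|\bW\| .
\]
The only remaining term of $\cR$ is $\eta^4c\nabla_a^2\bW=\eta^4\nabla_a(c\nabla_a\bW)+\eta^4c\nabla_a\bW$. It has the form $\bg_0+\nabla\cdot\bg_1+\p_t\bg_2$, where $\|(\bg_0,\bg_1)\|\la\eta\|\bW\|$ and $\bg_2=a\eta^4c\nabla_a\bW$. Lemma \ref{lem.loc}(i) gives $\|\bg_2\|+\eta^2\|\nabla\bg_2\|\la\eta^3\|\bW\|$. This proves \eqref{estR}.

In $\cQ$, each of $f_0,f_1,\bg_0,\bg_1,\bg_2$ is bounded pointwise by $C(|\theta|+|\nabla\theta|+|\bW|)|\widetilde\bW|$. Here $\bg_2=\eta c\theta\widetilde\bW$, so $\eta^2\|\nabla\bg_2\|\la\|\theta\widetilde\bW\|$ by Lemma \ref{lem.loc}(i). This proves \eqref{estQ}.
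\end{proof}

We return to our solution $\bU$ and account for its inflow data.

\begin{lemma}\label{lem.rep}
For every $m$ and every $s<1$,
\begin{equation}\label{rep}
\cN_{0,s}\Big(H_m\bU-(e^{-k^2t}\theta_0,0)-\cT_m\cF(\bU)\Big)\la\eta\eps .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{data}, $\bW_0:=\bW|_{t=0}$ is the sum of $\eta c$ and a function which, with all its derivatives, is $O(\eta\nu^N)=O(\eta^2\eps)$. The pair
\[
\bU_{\rm in}=\big(\theta_0-\delta^{-1}(1-e^{-t})\nabla\cdot\bW_0,\ e^{-t}\bW_0\big)
\]
satisfies the divergence relation and equals $\bU$ at $t=0$. It is the sum of $(\theta_0,0)$, a slow function, and a function which is $O(\eta\eps)$ with all its derivatives. Since $k^2\sim\eta$, the function $\cL\bU_{\rm in}$ is slow up to $O(\eta\eps)$, and $(1-e^{-k^2t})\theta_0$ and its gradient are $O(\eta T\eps)$ in $Q_1$.

Apply Lemma \ref{lem.formula} to $\bU-\bU_{\rm in}$. Slow terms are removed by Lemma \ref{lem.loc}(iii). The terms of size $\eta\eps$, and the forcing that vanishes on $Q_1$, are bounded by \eqref{La} and Lemma \ref{lem.loc}(ii). This gives \eqref{rep}.
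\end{proof}

\begin{lemma}[Smallness of $\theta$]\label{lem.small}
For every $s<1$, $\cN_{0,s}(\bU)\la\eta^{6\alpha}$.
\end{lemma}

\begin{proof}
We have $S_0\theta_0=0$ and $|\bW|\le C\eta^{8\alpha}$. By \eqref{thetaW}, $|S_0\theta|\le CTK\eta^{8\alpha-1}\la\eta^{6\alpha}$. Since $K\le1$, Bernstein's inequality gives $\cN_{0,1}(S_0\bU)\la\eta^{6\alpha}$.

For the high frequencies we use \eqref{rep} with $m=0$, and estimate $\cT_0\cF(\bU)$ in the norm $\cN'_{0,s'}$. By \eqref{La}, the term $(W_2,0)$ in \eqref{F} contributes $\eta^{8\alpha}$. The slow term is negligible. By \eqref{hyp}, $|\theta e_2|+|\eta c\theta^2|\le C|\theta|$ on $Q_1$, so these two terms contribute $\eta^2\|\theta\|_{0,s}$ by \eqref{Lb}. By Lemma \ref{lem.RQ}, $\cR$ and $\cQ$ contribute $(\eta^\alpha+\eta^{8\alpha})\cN_{0,s}(\bU)$. Adding the known bound on $\bW$, and using $\eps\le C\eta^7$, we obtain
\[
\cN_{0,s'}(\bU)\la\eta^{6\alpha}+\eta^\alpha\cN_{0,s}(\bU)\qquad\text{for all }s'<s\le1 .
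\]
By tameness, $\cN_{0,1}(\bU)$ is at most a fixed power of $\eta^{-1}$. A fixed finite number of iterations completes the proof.
\end{proof}

\begin{lemma}[One step in frequency]\label{lem.step}
Let $\bZ_m=H_m\bU$. For $s'<s<1$,
\begin{equation}\label{step}
\cN_{1,s'}(\bZ_{m+1}-\bZ_*)\la\eta^\alpha\big(\eps+\cN_{1,s}(\bZ_m)\big).
\end{equation}
\end{lemma}

\begin{proof}
Fix $s''\in(s',s)$ and split $\bU=S_m\bU+\bZ_m$. Both parts are tame and satisfy the divergence relation. By Lemmas \ref{lem.small} and \ref{lem.loc}(ii), both have $\cN_{0,s}\la\eta^{6\alpha}$. We write
\begin{align*}
\cR(\bU)&=\cR(S_m\bU)+\cR(\bZ_m),\\
\cQ(\bU,\bW)&=\cQ(S_m\bU,S_m\bW)+\cQ(\bZ_m,\bW)+\cQ(S_m\bU,H_m\bW),\\
c\theta^2&=c(S_m\theta)^2+c(\theta+S_m\theta)H_m\theta .
\end{align*}
By Lemma \ref{lem.loc}(iii), the first term on each right-hand side is negligible after applying $H_{m+1}$, and so is $\eta^{-1}c$. To the other terms we apply Lemma \ref{lem.RQ} and \eqref{La}, placing the weight $e^{-t}$ on the high-frequency factor. Their images under $\cT_{m+1}$ have $\cN_{1,s''}\la\eta^\alpha\cN_{1,s}(\bZ_m)$.

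The remaining term of $\cF(\bU)$ is $-(W_2,\theta e_2)$. Since $H_{m+1}=H_{m+1}H_m$, we may replace $\bU$ by $\bZ_m$ in it and then apply \eqref{Lc}. Define
\[
\cB(\theta,\bW)=\big(W_2,\PP(\theta e_2)\big).
\]
Then \eqref{rep} becomes
\begin{equation}\label{Volt}
\bZ_{m+1}=e^{t\Delta}(\theta_0,0)-I\cB\bZ_{m+1}+\bE,\qquad
\cN_{1,s''}(\bE)\la\eta^\alpha\big(\eps+\cN_{1,s}(\bZ_m)\big).
\end{equation}
This identity shows that $\bE$ has spectrum in $\{|\xi|\ge K\}$ and that its $X$ derivatives obey tame bounds.

The function $\mathbf Y=\bZ_{m+1}-\bE$ solves $\mathbf Y_t=(\Delta-\cB)\mathbf Y-\cB\bE$ with data $(\theta_0,0)$. As $\theta_0$ depends only on $X_3$, we have $\PP(\theta_0e_2)=\theta_0e_2$ and $e^{t(\Delta-\cB)}(\theta_0,0)=\bZ_*$. Hence
\begin{equation}\label{Duh}
\bZ_{m+1}-\bZ_*=\bE-\int_0^te^{(t-\tau)(\Delta-\cB)}\cB\bE(\tau)\,d\tau .
\end{equation}
The symbol of $\cB$ is homogeneous of degree zero and satisfies $\cB^3=\varsigma\cB$, where $\varsigma=\xi_3^2/|\xi|^2\in[0,1]$. Therefore
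\[
e^{-t\cB}\cB=\cosh(t\sqrt\varsigma)\,\cB-\frac{\sinh(t\sqrt\varsigma)}{\sqrt\varsigma}\,\cB^2 .
\]
The two scalar factors are power series in $\varsigma$ with nonnegative coefficients. Their $j$th derivatives on $[0,1]$ are thus largest at $\varsigma=1$, where they are at most $C_j(1+t)^je^t$. It follows that, for $|\xi|\sim\Lambda$,
\[
\big|\p_\xi^j\big(e^{-t|\xi|^2}e^{-t\cB}\cB\big)\big|\le C_j\Lambda^{-j}(1+t)^j\,e^{t}\,e^{-t\Lambda^2/C}.
\]
In the norm with $\lambda=1$ the factor $e^{t-\tau}$ is cancelled exactly by the weights, and $(1+t)^j\la1$ in $Q_1$. So for $\lambda=1$ the integral operator in \eqref{Duh} is $\cO(\langle\Lambda\rangle^{-2})$. Summing over the blocks, the integral has $\cN_{1,s'}\la\|\bE\|_{1,s''}$. Together with \eqref{Volt}, this gives \eqref{step}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.main}]
The first estimate is Lemma \ref{lem.small}. Since $\cN_{1,1}(\bZ_*)\le C\eps$, Lemma \ref{lem.step} gives
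\[
\cN_{1,s'}(\bZ_{m+1})\la\eps+\eta^\alpha\cN_{1,s}(\bZ_m).
\]
We start from $\cN_{1,s}(\bZ_0)\la1$. By induction, $\cN_{1,s}(\bZ_m)\la\eps+\eta^{m\alpha}$ for all $m$ and all $s<1$. For $m\ge8N/\alpha$ the right-hand side is $O(\eps)$. One more application of \eqref{step} gives the second estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Take $s=\frac12$ and $m\ge8N/\alpha+1$. Recall that $\eps e^T=1$, that $k^2T\to0$, and that $\eps$ is comparable to a fixed power of $\eta$. The second estimate in \eqref{main.est}, evaluated at $(t,X)=(T,0)$, gives
\[
|H_m\theta(T,0)|\ge\eps e^{-k^2T}\cosh T-C\eta^{\alpha/2}\eps e^T\ge\tfrac12-o(1).
\]
The first estimate and Lemma \ref{lem.loc}(ii) give $|H_m\theta(T,0)|\la\eta^{6\alpha}$. This is a contradiction.
\end{proof}

\section{Construction of Counterexamples}

Let $\Sigma'$ be the window $\Sigma$ with $r$ replaced by $r/2$. Fix a smooth $\phi(Y,z)$, supported in the interior of $\Sigma$ and equal to $1$ on $\Sigma'$. We apply Theorem \ref{thm.main} on $\Sigma'$.

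\subsection{Perturbations Beyond All Orders}

\begin{proof}[Proof of Theorem \ref{thm.inst}]
For each $j\ge1$, apply Theorem \ref{thm.main} with $N=M=j$, $\alpha=1/j$ and $\mathbf d^\nu=0$. Its conclusion holds for $\nu<\nu_j$, and we may assume that $\nu_j$ decreases strictly to zero. Set $N(\nu)=j$ for $\nu_{j+1}\le\nu<\nu_j$, and $N(\nu)=1$ for $\nu\ge\nu_1$. Define
\[
\tilde u^\nu=\nu^{N(\nu)}n^{-1}\p_z\big(\phi(y/\sqrt\nu,z)\sin nz\big).
\]
This function has mean zero and equals $\nu^{N(\nu)}\cos nz$ on $\Sigma'$. It satisfies $\|\tilde u^\nu\|_{C^m}\le C_m\nu^{N(\nu)-m}$, and $N(\nu)\to\infty$.

Leray's theorem \cite[Theorem IX.4.1]{Ga} provides a weak solution of \eqref{NS}, for every $\nu>0$, in a bounded Lipschitz domain with connected boundary, for any $H^{1/2}$ boundary data of zero flux. This gives existence.

It suffices to prove \eqref{far} for $\alpha<\frac18$. Suppose that a weak solution with the perturbed inflow violates \eqref{far}. It is bounded, hence smooth in $\cD_\nu$ by (R). For small $\nu$ it satisfies, in $\cD_\nu$,
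\[
|u|\le C\le N(\nu),\qquad |v|+|w|\le C\sqrt\nu+2\nu^{\frac38+\alpha}\le\nu^{\frac38+\frac1{N(\nu)}} .
\]
This contradicts the choice of $N(\nu)$. The argument uses no boundary condition other than the inflow.
\end{proof}

\subsection{Generic Inflow Profiles}

\begin{proof}[Proof of Theorem \ref{thm.gen}]
For large integers $j$, let $E_j$ be the set of $\tilde U\in\mathcal U$ with the following property: for every $\nu\le1/j$, some solution with inflow $\big(U,(V[U],0)\big)$, where $U=\bar U+\tilde U$, satisfies \eqref{P} in $\cD_\nu$ with $M=j$ and $\alpha=1/j$. Any $\tilde U$ for which the conclusion fails lies in some $E_j$. Since $\mathcal U$ is a Baire space, it suffices to show that $E_j$ is closed in $\mathcal U$ and has empty interior.

Let a sequence in $E_j$ converge in $\mathcal U$, and fix $\nu\le1/j$. By \eqref{VU}, the inflows converge in $C^\infty(\Sigma)$. The corresponding solutions are uniformly bounded. By (R), after normalizing the pressures, a subsequence converges smoothly on compact subsets of $\cD_\nu$, up to $x=0$. The limit is a solution with the limiting inflow, and it satisfies \eqref{P}. Thus $E_j$ is closed.

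Now let $\tilde U\in\mathcal U$. Any neighborhood of $\tilde U$ contains a $C^N$ ball about $\tilde U$ for some integer $N\ge1$. Set
\[
\tilde U^\nu=\tilde U+\nu^N\phi\cos nz,\qquad\text{so that}\qquad \|\tilde U^\nu-\tilde U\|_{C^N}\le C\nu^{7N/16}\to0 .
\]
We have $V[\bar U+\tilde U^\nu]=V[U]+\nu^Nd^\nu$, where
\[
d^\nu=\int_0^1V'[U+\tau\nu^N\phi\cos nz](\phi\cos nz)\,d\tau
\]
and $V'$ is the differential of $V$. Formula \eqref{VU} differentiates and integrates in $Y$ only, and $U$ is bounded below on the support of $\phi$. Hence $|\p_Y^i\p_z^ld^\nu|\le C_{il}n^l$ on $\Sigma$. Theorem \ref{thm.main}, applied to the fixed background $\big(U,(V[U],0)\big)$ with $\mathbf d^\nu=(d^\nu,0)$, shows that $\tilde U^\nu\notin E_j$ for small $\nu$. So $E_j$ has empty interior.

Finally, the normal component of $\bu_E$ is $O(\sqrt\nu)$ in $\cD_\nu$. Therefore \eqref{exp} with error $O(\nu^{3/8+\alpha})$ implies \eqref{P} with a smaller $\alpha$, which gives the last assertion.
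\end{proof}

\subsection{An Exact Planar Solution}

We use one of Hamel's spiral flows \cite{Ham}.

\begin{proof}[Proof of Proposition \ref{prop.Hamel}]
In polar coordinates $(\varrho,\varphi)$, let $s=\varphi-\log\varrho$. The wall is an arc of $\{s=0\}$, oriented toward the origin. The fluid lies in $\{s>0\}$, which is the concave side. Let $\bu_E=-(\mathbf e_\varrho+\mathbf e_\varphi)/\varrho$. This is a potential flow tangent to the level curves of $s$.

The field $f(s)\bu_E$ has a stream function $\psi(s)$ with $\psi'=-f$, and
\[
\Delta\psi=-2\varrho^{-2}f',\qquad f\bu_E\cdot\nabla\Delta\psi=-4\varrho^{-4}ff',\qquad \Delta^2\psi=-2\varrho^{-4}(2f'''+4f''+4f').
\]
The vorticity equation is therefore $2ff'=\nu(2f'''+4f''+4f')$. Consequently $\bu_s^\nu=F^\nu(s/\sqrt\nu)\,\bu_E$ solves \eqref{NS}, with the no-slip condition, if
\begin{equation}\label{ode}
2F''+4\sqrt\nu\,F'+4\nu(F-1)=F^2-1,\qquad F(0)=0,\qquad F(\infty)=1 .
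\end{equation}
For $\nu=0$, a solution $F^0$ is given by $F'=(1-F)\sqrt{(F+2)/3}$. It has positive derivative and tends to $1$ exponentially. The point $(F,F')=(1,0)$ is a hyperbolic saddle, and its stable manifold crosses $\{F=0\}$ transversally. The stable manifold theorem, with parameter $\sqrt\nu$, gives solutions $F^\nu$ of \eqref{ode} for small $\nu$, with $F^\nu-F^0=O(\sqrt\nu)$ in every $C^m([0,\infty))$.

On the wall, $u_e=|\nabla s|=\sqrt2/\varrho$ and $u_e'=u_e^2/2$. The function $u_P=u_eF^0(u_eY)$ then satisfies
\[
u_P\p_xu_P+v_P\p_Yu_P-\p_Y^2u_P=u_eu_e'(F^0)^2-u_e^3(F^0)''=u_eu_e'=-p_E',
\]
which is \eqref{Pr}. For small $y_*$ we have $s\sim y$, $s=u_ey+O(y^2)$ and $\bu_E=u_e\bt+O(y)$ in $\Omega$. Together with the exponential decay of $1-F^0$ and $(F^0)'$, this gives \eqref{exp}. The functions $s/\sqrt\nu$ and $\nu^{-1/2}\bu_E\cdot\bn$ are bounded with all derivatives in the variables $(x,Y)$ for bounded $Y$, so $\bu_s^\nu$ is of Prandtl type. Since $\kappa(0)>0$ and $(F^0)'>0$, condition \eqref{Ray} holds at any $Y_0>0$ for small $\nu$.
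\end{proof}

\end{document}
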